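\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bw}{\boldsymbol w}
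\newcommand{\bY}{\boldsymbol Y}
\newcommand{\bZ}{\boldsymbol Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}

\title[Blow-up for the multicomponent Cahn--Hilliard equation]{Finite-time blow-up for the Ginzburg--Landau and the ternary\\ Cahn--Hilliard equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This work concerns the Cahn--Hilliard equation with constant mobility for an order parameter with at least two components, on a flat torus or on a cube with Neumann conditions. The potential may be the Ginzburg--Landau potential, the usual polynomial triple well of ternary mixtures, or any other potential with the same leading part. We prove that, in every sufficiently large space dimension, some smooth initial data produce solutions that become unbounded in finite time, although the free energy is coercive and nonincreasing. The singularity is described by a radial self-similar solution that rotates in the target space. To construct it we send the dimension to infinity, which leads to a backward heat equation with a cubic flux, and we show that a resonance among four waves sustains a profile when the rotation is fast. The scalar equation is not covered.
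\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A mixture cooled below its critical temperature splits into regions of different composition. Since the work of Cahn and Hilliard \cite{CH}, this process has been described by a conserved order parameter whose evolution lowers a free energy. When there are more than two constituents, or when the ordered states have a continuous symmetry, the order parameter is a vector (see \cite{EL,Bray}). Let $\T^d=\R^d/\mathbb Z^d$ and $N\ge1$. With constant mobility, the equation for $\varphi:[0,T)\times\T^d\to\R^N$ is
\begin{equation}\label{eq:CH}
\begin{cases}
\partial_t\varphi=\Delta\mu&\quad\text{in }(0,T)\times\T^d,\\
\mu=-\Delta\varphi+F'(\varphi)&\quad\text{in }(0,T)\times\T^d,\\
\varphi(0)=\varphi_0&\quad\text{in }\T^d,
\end{cases}
\end{equation}
where $F'$ is the gradient of a potential $F:\R^N\to\R$. Two polynomial potentials are in common use. The Ginzburg--Landau potential
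\[
F_{\rm GL}(s)=\tfrac14(|s|^2-1)^2
\]
gives the conserved $O(N)$ model of phase ordering \cite{Bray}. A ternary mixture with concentrations $c_1+c_2+c_3=1$ and equal surface tensions is described by the triple well
\[
F_{\rm ter}(c)=\sum_{i=1}^3c_i^2(1-c_i)^2
\]
(see \cite{BL}), and in this case $N=2$. System \eqref{eq:CH} is the gradient flow in $H^{-1}$ of
\[
\mathcal E(\varphi)=\int_{\T^d}\tfrac12|\nabla\varphi|^2+F(\varphi)\:\d x .
\]
For both potentials this energy is coercive and convex up to a quadratic term. However, \eqref{eq:CH} has no maximum principle, and it is natural to ask whether smooth solutions stay bounded.

In low dimension they do, by energy estimates that go back to Elliott and Zheng \cite{EZ}. Caffarelli and Muler \cite{CM} proved an $L^\infty$ bound for the scalar equation in every dimension when $F'$ is linear at infinity, which excludes quartic potentials. \'Alvarez-Caudevilla and Galaktionov \cite{AG} studied the scalar equation $\partial_tu=\Delta(-\Delta u+|u|^{p-1}u)$ and obtained global bounds for $p\le\frac{d+2}{d-2}$. They pointed out that blow-up becomes plausible beyond this range, and left open whether self-similar singularities exist. The analogous question for monotone reaction--diffusion systems is raised in \cite{KSZ}. To our knowledge, the published blow-up results for Cahn--Hilliard equations with constant mobility, such as \cite{EZ,EGW}, all concern potentials that are unbounded from below.

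For dispersive equations, a coercive energy is by now known to be compatible with blow-up. Tao \cite{Tao} showed this for wave systems with a specially designed potential, and Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for the defocusing Schr\"odinger equation itself; see \cite{OAI,BCGS,CIP} for recent developments. Several of these constructions use self-similar solutions with a rotating phase, an ansatz also used by Plech\'a\v c and \v Sver\'ak \cite{PS} for the focusing complex Ginzburg--Landau equation.

Here we answer the boundedness question in the negative for the gradient flow \eqref{eq:CH}, with the potential $F_{\rm GL}$ for every $N\ge2$ and with the potential $F_{\rm ter}$, in all large dimensions. The main step is the construction of a rotating self-similar solution of
\begin{equation}\label{eq:cubic}
\partial_tu=\Delta(-\Delta u+|u|^2u),\qquad u:(-\infty,0)\times\R^d\to\C .
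\end{equation}
Our method needs two components, and it does not settle the case $N=1$.

Let us describe the argument informally. In the variable $\xi=|x|^2/(2d)$ the radial Laplacian tends to $\partial_\xi$ as $d\to\infty$, and \eqref{eq:cubic} becomes the backward heat equation $\partial_tu=-\partial_\xi^2u+\partial_\xi(|u|^2u)$. Formal limits of large dimension are familiar in the study of gravitational collapse \cite{RW,EEG}. In our case the limit is ill posed in time. We make it regular by writing $u$ as a superposition of exponentials $e^{\lambda t}$ with $\lambda>0$, because $\Delta(\lambda+\Delta^2)^{-1}$ is an integral of the heat semigroup and can be bounded independently of $d$. The limit equation has the free waves $e^{ik\xi+k^2t}$, and the identities
\[
2+2-1=3,\qquad 2^2+2^2+1^2=3^2
\]
show that the cubic term drives the wave number $3k$ resonantly from the wave numbers $2k$ and $k$. When the rotation is fast, this transfer to smaller scales can be computed by stationary phase. It reproduces the profile for one amplitude and for a sequence of rotation speeds. A Leray--Schauder degree argument turns this computation into an exact solution for large finite $d$. The solution is then placed on the torus by adjusting finitely many unstable directions, as is done for instance in \cite{CRS}.

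The paper is organized as follows. Section \ref{sec:main} contains the notation, the assumptions and the statements. The self-similar solution is constructed in Section \ref{sec:profile}, and blow-up for \eqref{eq:CH} is proved in Section \ref{sec:torus}.

\section{Preliminaries and main results}\label{sec:main}

\subsection{Functional setting and notation}
For $L>0$ we set $Q_L=(-\frac L2,\frac L2)^d$. We identify $\C$ with the plane spanned by the first two coordinate vectors of $\R^N$. For $y\in\C^4$ and $\gamma\in\mathbb N^4$ we write $y^\gamma=\prod_jy_j^{\gamma_j}$ and $|\gamma|=\sum_j\gamma_j$. The letters $C$ and $c$ stand for positive constants whose values may change. We use the homotopy invariance, the product formula and the solution property of the Leray--Schauder degree, as presented in \cite[Chapter 2]{Deimling}.

\smallskip\noindent\emph{The biharmonic heat kernel.} The kernel of $e^{-t\Delta^2}$ on $\R^d$ is $G_t(x)=t^{-d/4}G_1(t^{-1/4}x)$, where $G_1$ is a Schwartz function. Hence
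\begin{equation}\label{eq:kernel}
\int_{\R^d}|x|^m\,|\nabla^jG_t(x)|\:\d x\le C\,t^{(m-j)/4},\qquad j,m\ge0,
\end{equation}
with $C=C(d,j,m)$. A bounded distributional solution of \eqref{eq:CH} or \eqref{eq:cubic} satisfies the Duhamel formula. By \eqref{eq:kernel} and the usual bootstrap, it is smooth after the initial time and is determined by its initial value.

\smallskip\noindent\emph{A turning point problem.} We need the classical Airy approximation for the equation
\begin{equation}\label{eq:weber}
w''=4\omega^2(1-\xi^2)\,w,\qquad \xi\in[0,2].
\end{equation}
Set $\varsigma(\xi)=2\int_\xi^1\sqrt{1-s^2}\,\d s$ for $\xi\le1$ and $\varsigma(\xi)=0$ for $\xi\ge1$. For $\xi\ge1$ set $\Theta(\xi)=2\int_1^\xi\sqrt{s^2-1}\,\d s$.

\begin{lem}[{\cite[Chapter 11, Theorem 3.1]{Olver}}]\label{lem:airy}
For large $\omega$, equation \eqref{eq:weber} has solutions $w_1,w_2$ such that, on $[0,2]$,
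\[
|w_1|+\omega^{-1}|w_1'|\le C\omega^{1/6}e^{-\omega\varsigma},\qquad |w_2|+\omega^{-1}|w_2'|\le C\omega^{1/6}e^{\omega\varsigma}.
\]
On compact subsets of $(1,2]$,
\[
w_1=(\xi^2-1)^{-1/4}\cos(\omega\Theta-\tfrac\pi4)+O(\omega^{-1}),\qquad
w_2=(\xi^2-1)^{-1/4}\sin(\omega\Theta-\tfrac\pi4)+O(\omega^{-1}),
\]
and the derivatives of the remainders are $O(1)$. In particular the Wronskian is $2\omega+O(1)$.
\end{lem}

\subsection{Structural assumptions}
Problem \eqref{eq:CH} is considered under the following hypotheses.
\begin{enumerate}[label=\textbf{(A\arabic*)},ref=\textbf{(A\arabic*)}]
\item\label{hyp:N} The number of components satisfies $N\ge2$.
\item\label{hyp:F} The potential $F\in C^\infty(\R^N)$ has the form $F(s)=\frac{c_0}4|s|^4+R(s)$, where $c_0>0$ and $|R''(s)|\le C(1+|s|)$ for all $s\in\R^N$.
\end{enumerate}

\begin{remark}\label{rem:examples}
The potential $F_{\rm GL}$ clearly satisfies \ref{hyp:F}. For the ternary mixture, write $c_i=\frac13+s_i$, so that $s$ ranges over the plane $s_1+s_2+s_3=0$. On this plane $s_1^4+s_2^4+s_3^4=\frac12|s|^4$. Hence $F_{\rm ter}$ is $\frac12|s|^4$ plus a cubic polynomial, and it satisfies \ref{hyp:F} with $N=2$. With $W(c)=c^2(1-c)^2$, system \eqref{eq:CH} then reads
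\begin{equation}\label{eq:ternary}
\partial_tc_i=\Delta\Big(-\Delta c_i+W'(c_i)-\frac13\sum_{j=1}^3W'(c_j)\Big),\qquad c_1+c_2+c_3=1 .
\end{equation}
\end{remark}

\subsection{Main results}
We first fix the notion of blow-up.

\begin{defin}
A classical solution of \eqref{eq:CH} on $[0,T)$ is a function $\varphi\in C^\infty([0,T)\times\T^d;\R^N)$ satisfying \eqref{eq:CH} pointwise. It blows up at $T<\infty$ if $\|\varphi(t)\|_{L^\infty}\to\infty$ as $t\to T^-$.
\end{defin}

The first result provides the profile of the singularity. It is proved in Section \ref{sec:profile}.

\begin{thm}\label{thm:profile}
There exists $d_0\in\mathbb N$ with the following property. For every $d\ge d_0$ there are $\omega>0$ and a radial function $U\in C^\infty(\R^d;\C)$, with $U\not\equiv0$ and $|U(x)|\le C(1+|x|)^{-1}$, such that
\[
u_*(t,x)=(-t)^{-\frac14+\frac{i\omega}2}\,U\big((-t)^{-1/4}x\big)
\]
solves \eqref{eq:cubic}.
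\end{thm}

The second result, proved in Section \ref{sec:torus}, shows that this singularity forms from smooth periodic data.

\begin{thm}\label{thm:blowup}
Assume \ref{hyp:N}--\ref{hyp:F} and let $d\ge d_0$. There are $T>0$, $\delta>0$ and a classical solution $\varphi$ of \eqref{eq:CH} on $[0,T)$ such that
\[
\sup_{x\in Q_1}\big|\varphi(t,x)-c_0^{-1/2}u_*(t-T,x)\big|\le C(T-t)^{-\frac14+\delta}\qquad\forall\,t\in[0,T).
\]
In particular $\varphi$ blows up at $T$, and $(T-t)^{1/4}\|\varphi(t)\|_{L^\infty}\to c_0^{-1/2}\|U\|_{L^\infty}$. Moreover, $\varphi$ and $\mu$ satisfy homogeneous Neumann conditions on $\partial Q_1$.
\end{thm}

In view of Remark \ref{rem:examples}, we obtain at once the following consequence.

\begin{cor}
Let $d\ge d_0$. Then the ternary system \eqref{eq:ternary}, and the equation $\partial_t\varphi=\Delta(-\Delta\varphi+(|\varphi|^2-1)\varphi)$ with any $N\ge2$, have classical solutions on $\T^d$ that blow up in finite time.
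\end{cor}

\begin{remark}
The threshold $d_0$ does not depend on $N$ or $F$. It comes from a compactness argument and is not explicit. We make no claim about the stability of the singularity.
\end{remark}

\section{Existence of self-similar solutions}\label{sec:profile}

The proof of Theorem \ref{thm:profile} takes several steps. We write the problem as a fixed point equation that also makes sense for $d=\infty$. We then prove a priori estimates for $d=\infty$ and large $\omega$, and use them to compute a degree for large finite $d$.

\subsection{The fixed point scheme}\label{ssec:scheme}
Radial functions on $\R^d$ are regarded as functions of $\xi=|x|^2/(2d)$, so that
\[
\Delta=\partial_\xi+\frac{2\xi}d\,\partial_\xi^2 .
\]
Throughout this section $60\le d\le\infty$. When $d=\infty$, it is understood that $\Delta=\partial_\xi$ and $e^{s\Delta}\Psi=\Psi(\cdot+s)$.

Let $\kappa>0$ be a parameter to be chosen in Subsection \ref{ssec:limit}. Put $M=d/10$ and
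\[
\rho_d(\xi)=(1+\xi)^{-2}\Big(1+\frac{\kappa\xi^2}M\Big)^{-M},\qquad \rho_\infty(\xi)=(1+\xi)^{-2}e^{-\kappa\xi^2}.
\]
Let $X_d$ and $Y_d$ be the real Banach spaces of continuous functions $[0,\infty)\to\C$ with the norms
\[
\|\Phi\|_{X_d}=\sup_{\xi\ge0}\frac{|\Phi(\xi)|}{\rho_d(\xi)},\qquad
\|\Psi\|_{Y_d}=\sup_{\xi\ge0}\frac{(1+\xi)|\Psi(\xi)|}{\rho_d(\xi)} .
\]
For $\omega\ge1$ we write $\nu=-\frac12+i\omega$. For $\beta\in\{\frac14,\frac34\}$ and $\Phi\in X_d$ we define
\[
\cL_\beta\Phi(t,\xi)=\int_0^\infty e^{\lambda t}\lambda^{\beta-1-\frac{i\omega}2}\,\Phi(\sqrt\lambda\,\xi)\:\d\lambda,\qquad \Re t\le0,\quad\xi>0 .
\]
A change of variables gives, for $r>0$,
\begin{equation}\label{eq:homog}
\begin{gathered}
\cL_\beta\Phi(r^2t,r\xi)=r^{-2\beta+i\omega}\cL_\beta\Phi(t,\xi),\\
|\cL_{1/4}\Phi(t,\xi)|\le C\|\Phi\|_{X_d}\min\big\{|\Re t|^{-1/4},\,\xi^{-1/2}\big\}.
\end{gathered}
\end{equation}
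Products of such transforms correspond to convolutions in $\lambda$. Thus $u=\cL_{1/4}\Phi$ satisfies
\begin{equation}\label{eq:product}
u(t,\xi)^2\,\overline{u(\bar t,\xi)}=\cL_{3/4}\big[\cC_\omega(\Phi)\big](t,\xi),
\end{equation}
where, the integral being over the simplex $s_j>0$, $s_1+s_2+s_3=1$,
\[
\cC_\omega(\Phi)(\xi)=\int\Phi(\sqrt{s_1}\xi)\,\Phi(\sqrt{s_2}\xi)\,\overline{\Phi(\sqrt{s_3}\xi)}\;(s_1s_2s_3)^{-\frac34}\Big(\frac{s_3}{s_1s_2}\Big)^{\frac{i\omega}2}\:\d s_1\,\d s_2 .
\]
Finally, we set
\[
\cR_d^\pm=(\Delta\mp i)^{-1}=-\int_0^\infty e^{\mp is}e^{s\Delta}\:\d s,\qquad
\cG_d=\tfrac12(\cR_d^++\cR_d^-)=\Delta(1+\Delta^2)^{-1}.
\]
If $d<\infty$ and $\Phi=\sqrt\omega\,\cG_d\cC_\omega(\Phi)$, then $\omega^{1/4}\cL_{1/4}\Phi$ solves \eqref{eq:cubic}; see Subsection \ref{ssec:ident}.

To compute a degree, we add an explicit source whose coefficient will vanish in the end. Fix a function $\chi(\tau)=\int\widehat\chi(k)e^{-ik\tau}\d k$ with $\widehat\chi\in C_c^\infty(-1,1)$ and
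\begin{equation}\label{eq:chi}
\int_\R\chi(\tau)\,e^{-4i\tau^2}\:\d\tau=-\sqrt2 .
\end{equation}
This is possible because the Fourier transform of $e^{-4i\tau^2}$ has no zeros. Define
\[
\sigma_\omega(\zeta)=\sqrt\omega\;e^{-2i\omega(\zeta-\frac34)}\,\chi\big(\sqrt\omega\,(\zeta-\tfrac34)\big).
\]
The function $t\mapsto\sigma_\omega(8i\omega t)$ is a superposition of exponentials $e^{\lambda t}$ with $|\lambda-16\omega^2|<8\omega^{3/2}$. Hence there is $\Sigma_\omega\in C_c^\infty(0,\infty)$, depending continuously on $\omega$, such that $\cL_{3/4}\Sigma_\omega(t,1)=\sigma_\omega(8i\omega t)$. For $|\Im\zeta|\le32/\omega$ and every $m$,
\begin{equation}\label{eq:sigma}
|\sigma_\omega(\zeta)|+\omega^{-1}|\sigma_\omega'(\zeta)|\le C_m\sqrt\omega\,\big(1+\sqrt\omega\,|\zeta-\tfrac34|\big)^{-m}.
\end{equation}

We shall study the equation
\begin{equation}\label{eq:aux}
\Phi=\cG_d\big(\theta\sqrt\omega\,\cC_\omega(\Phi)+b\,\Sigma_\omega\big),\qquad\theta\in[0,1],\quad b\in\C .
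\end{equation}
With $t_\omega=(8i\omega)^{-1}$, we measure its solutions by the two functionals
\[
A(\Phi,\omega)=\cL_{1/4}\Phi(0,1),\qquad
\mathfrak m(\Phi,\omega)=\max_\pm\ \max_{1/\omega\le\xi\le2}\big|\cL_{1/4}\Phi(\pm t_\omega,\xi)\big| .
\]
By dominated convergence, both are continuous along sequences such that $\omega$ converges, $\Phi$ converges locally uniformly, and $|\Phi|\le C(1+\xi)^{-2}$.

\subsection{Uniform estimates with respect to \texorpdfstring{$d$}{d}}
The operators just introduced satisfy the following bounds.

\begin{lem}\label{lem:ops}
With an absolute constant $C$, we have $\|\cC_\omega(\Phi)\|_{Y_d}\le C\|\Phi\|_{X_d}^3$. For $\Psi\in Y_d$,
\begin{equation}\label{eq:green}
|\cR_d^\pm\Psi(\xi)|\le\frac{2\|\Psi\|_{Y_d}}{2+\min\{\kappa\xi^2,M\}}\,\rho_d(\xi),\qquad
|\partial_\xi\cR_d^\pm\Psi(\xi)|\le2\|\Psi\|_{Y_d}.
\end{equation}
If $d<\infty$, the right-hand side of \eqref{eq:aux} is a continuous function of $(\Phi,b,\omega,\theta)$ with values in $X_d$, and it maps bounded sets to relatively compact sets.
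\end{lem}

\begin{proof}
On the simplex, $\prod_j(1+\kappa s_j\xi^2/M)\ge1+\kappa\xi^2/M$. Moreover one of the $s_j$ is at least $\frac13$, and it contributes a factor $C(1+\xi)^{-2}$. Each of the other two contributes
\[
\int_0^1s^{-3/4}(1+\sqrt s\,\xi)^{-2}\:\d s\le C(1+\xi)^{-1/2}.
\]
This proves the first bound, also for $d=\infty$.

Next, let $\phi=\rho_d/(1+\xi)$ and $\psi(\xi)=\int_\xi^\infty\phi$. Since $\xi|\phi'|\le(3+2M)\phi$ and $d\ge60$, we have
\[
-\Delta\psi=\phi+\frac{2\xi}d\,\phi'\ge\frac\phi2 .
\]
The semigroup $e^{s\Delta}$ preserves positivity, so $\int_0^\infty e^{s\Delta}\phi\,\d s\le2\psi$. The function $m(\xi)=2\kappa\xi^2/(1+\kappa\xi^2/M)$ is increasing and is at least $\min\{\kappa\xi^2,M\}$. On $[\xi,\infty)$ we have $-\rho_d'\ge(2+m(\xi))\phi$, whence $\psi\le\rho_d/(2+m)$. The first inequality in \eqref{eq:green} follows.

The function $\Phi^\pm=\cR_d^\pm\Psi$ therefore satisfies $|\Delta\Phi^\pm|=|\Psi\pm i\Phi^\pm|\le2\|\Psi\|_{Y_d}$. For $d=\infty$ this is the second inequality. For $d<\infty$ we use in addition
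\[
\partial_\xi\Phi^\pm(\xi)=\frac d2\,\xi^{-d/2}\int_0^\xi s^{d/2-1}\Delta\Phi^\pm(s)\:\d s .
\]

Let now $d<\infty$. Then $\cR_d^\pm$ is the convolution on $\R^d$ with an integrable, exponentially decaying kernel, while the weights are polynomial. So $\cG_d$ is bounded on $X_d$ and on $Y_d$. A sequence that is bounded in $Y_d$ and converges locally uniformly converges in $X_d$. This gives the continuity of $\cC_\omega(\Phi)$ in $X_d$. Together with \eqref{eq:green} and the Arzel\`a--Ascoli theorem, it also gives the compactness of $\cG_d:Y_d\to X_d$.
\end{proof}

\subsection{The limit problem}\label{ssec:ode}
The core of the proof is the following a priori estimate for $d=\infty$.

\begin{prop}\label{prop:apriori}
There are constants $\Gamma\in\C\setminus\{0\}$, $\ell>0$ and $\ell_0\in\R$ with the following property. For all $K,\eps>0$ there are $\bar\omega\ge1$ and a locally bounded function $\omega\mapsto R_\omega$ such that, if
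\[
\omega\ge\bar\omega,\qquad\tfrac14\le\kappa\omega^2\le4,\qquad\theta\in[0,1],\qquad|b|\le K,
\]
and if $\Phi\in X_\infty$ solves \eqref{eq:aux} for $d=\infty$ with $|A(\Phi,\omega)|\le K$ and $\mathfrak m(\Phi,\omega)\le\omega^{1/5}$, then
\begin{enumerate}[\rm(i)]
\item $\mathfrak m(\Phi,\omega)<\omega^{1/5}$;
\item $\|\Phi\|_{X_\infty}<R_\omega$;
\item the number $A=A(\Phi,\omega)$ satisfies $\big|e^{i\omega\ell_0}b+iA+\theta\,\Gamma e^{-i\omega\ell}|A|^2A\big|\le\eps$.
\end{enumerate}
\end{prop}

In this subsection and the next, $\Phi$ is as in the proposition. Constants may depend on $K$, and $o(1)$ refers to the limit $\omega\to\infty$, uniformly in $\Phi$, $b$, $\theta$ and $\kappa$. We begin by turning \eqref{eq:aux} into a system of ordinary differential equations.

Let $\Psi=\theta\sqrt\omega\,\cC_\omega(\Phi)+b\Sigma_\omega$ and $H=\frac i2(\cR_\infty^+-\cR_\infty^-)\Psi\in X_\infty$. Then $\Phi'=H+\Psi$ and $H'=-\Phi$. Hence $u=\cL_{1/4}\Phi$ and $h=(i\omega)^{-1}\cL_{3/4}H$ satisfy
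\begin{equation}\label{eq:uh}
\partial_\xi u=i\omega h+\cL_{3/4}\Psi,\qquad i\omega\,\partial_\xi h=-\partial_tu .
\end{equation}
By \eqref{eq:homog} we may write
\[
u=\xi^\nu f(\zeta),\qquad h=\xi^{\nu-1}q(\zeta),\qquad\zeta=\frac{8i\omega t}{\xi^2}.
\]
The integrals defining $u$ and $h$ converge for $\Re t\le\kappa\xi^2$. Thus $f$ and $q$ are holomorphic in the half-plane
\[
\Im\zeta<\eta,\qquad\eta:=8\kappa\omega\in[2/\omega,\,32/\omega],
\]
and continuous up to its boundary. Also $f(0)=A$. For any function $g$ on this half-plane we put $g^\sharp(\zeta)=\overline{g(-\bar\zeta)}$. By \eqref{eq:product} and \eqref{eq:uh},
\begin{equation}\label{eq:fq}
2\zeta f'=\nu f-i\omega q-n,\qquad2\zeta q'=8f'+(\nu-1)q,\qquad n:=\theta\sqrt\omega\,f^2f^\sharp+b\,\sigma_\omega .
\end{equation}
By continuity these equations also hold along the line $\Im\zeta=\eta$. We use them in two forms.

\smallskip\noindent\emph{Decomposition into waves.} For $|\Re\zeta|<1$, let $p_1=p_2=\sqrt{1-\zeta}$ and $p_3=p_4=\sqrt{1+\zeta}$, and set
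\[
k_j=\frac2{1+p_j}\quad(j=1,3),\qquad k_j=\frac2{1-p_j}\quad(j=2,4),\qquad\Lambda_j=\frac{k_j^2}8 .
\]
We call the indices $1,3$ slow and the indices $2,4$ fast. Define $y=(y_1,\dots,y_4)$ by
\[
f=y_1+y_2,\qquad q=k_1y_1+k_2y_2,\qquad y_3=y_1^\sharp,\qquad y_4=y_2^\sharp .
\]
We have
\[
k_1+k_2=k_1k_2=\frac4\zeta,\qquad k_2-k_1=\frac{4p_1}\zeta,\qquad(\zeta k_1)'=-(\zeta k_2)'=\frac1{p_1}.
\]
It follows that $y$ is holomorphic at $0$, with $y(0)=(A,0,\bar A,0)$. Substituting in \eqref{eq:fq}, we get
\begin{equation}\label{eq:modes}
y_j'=-i\omega\Lambda_jy_j-\frac{p_j'}{2p_j}\,y_j-\frac{y_{j^*}}{4\zeta p_j^2}+e_jn_j,\qquad j=1,\dots,4 .
\end{equation}
Here $j^*$ is the other index in the pair $\{1,2\}$ or $\{3,4\}$ containing $j$. Moreover $n_1=n_2=n$, $n_3=n_4=n^\sharp$, and $e_j=\pm k_j/(8p_j)$, with the plus sign for $j=1,4$.

We write the cubic part of $e_jn_j$ as $\theta\sqrt\omega\sum_\gamma c_{j\gamma}y^\gamma$. Each $c_{j\gamma}$ is a constant multiple of $e_j$. Each monomial has two factors from the pair containing $j$ and one from the other pair. Where the denominators do not vanish, we define
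\begin{equation}\label{eq:nf}
z_j=y_j+\theta\,\omega^{-1/2}B_j(\zeta,y),\qquad B_j(\zeta,y)=\sum_\gamma\frac{c_{j\gamma}}{i(\gamma\cdot\Lambda-\Lambda_j)}\,y^\gamma .
\end{equation}
This is Poincar\'e's normal form transformation (see \cite[Chapter 5]{Arnold}). It cancels the cubic terms:
\begin{equation}\label{eq:nfeq}
z_j'+i\omega\Lambda_jz_j=-\frac{p_j'}{2p_j}\,y_j-\frac{y_{j^*}}{4\zeta p_j^2}+e_j\sigma_j
+\frac\theta{\sqrt\omega}\Big(\partial_\zeta B_j+\sum_{m=1}^4\partial_{y_m}B_j\,\big(y_m'+i\omega\Lambda_my_m\big)\Big),
\end{equation}
where $\sigma_1=\sigma_2=b\sigma_\omega$ and $\sigma_3=\sigma_4=\bar b\sigma_\omega^\sharp$.

Let $S_j$ be the primitive of $\Lambda_j$, real on $(0,1)$, normalized by $S_1(0)=S_3(0)=0$, $S_2(1)=S_1(1)$ and $S_4(1)=0$. The amplitudes of the four waves are
\[
\alpha_j=p_j^{1/2}\,e^{i\omega S_j}\,y_j .
\]

\smallskip\noindent\emph{The system at a fixed time.} Setting $\zeta=\xi^{-2}$, define
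\[
\bu(\xi)=\big(\xi^\nu f(\zeta),\,\xi^{\nu-1}q(\zeta)\big),\qquad\bv(\xi)=\big(\xi^{\bar\nu}f^\sharp(\zeta),\,\xi^{\bar\nu-1}q^\sharp(\zeta)\big).
\]
For real $\xi$, the vector $\bu$ is $(u,h)$ at time $t_\omega$, and $\bv$ is the complex conjugate of $(u,h)$ at time $-t_\omega$. From \eqref{eq:uh} and the identity $2t\partial_tu+\xi\partial_\xi u=\nu u$ we obtain
\begin{equation}\label{eq:uv}
\begin{aligned}
\bu'&=\begin{pmatrix}0&i\omega\\-4\nu&4i\omega\xi\end{pmatrix}\bu+\big(\theta\sqrt\omega\,u_1^2v_1+\xi^{\nu-1}\sigma_1\big)\binom1{4\xi},\\
\bv'&=\begin{pmatrix}0&-i\omega\\4\bar\nu&4i\omega\xi\end{pmatrix}\bv+\big(\theta\sqrt\omega\,v_1^2u_1+\xi^{\bar\nu-1}\sigma_3\big)\binom1{-4\xi}.
\end{aligned}
\end{equation}
Up to bounded terms, these matrices are $i\omega$ times real matrices independent of $\omega$, whose eigenvalues are respectively
\begin{equation}\label{eq:eig}
2\xi\pm2\sqrt{\xi^2-1}\qquad\text{and}\qquad2\xi\pm2\sqrt{\xi^2+1}.
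\end{equation}

\subsection{Uniform estimates with respect to \texorpdfstring{$\omega$}{omega}}
We follow the solution from $\zeta=0$ to $\zeta=+\infty$. The first estimate deals with the singular point $\zeta=0$. There we move slightly above the real axis, where the fast waves are damped.

\begin{lem}\label{lem:origin}
There is $\zeta_0\in(0,\frac14)$ such that, for every fixed $\zeta_1\in(0,\zeta_0]$ and all large $\omega$, we have $|y|\le C$ on the segment $[0,\zeta_1]+i\eta$, and
\[
|\alpha(\zeta_1)-(A,0,\bar A,0)|\le C\zeta_1+o(1).
\]
The constant $C$ does not depend on $\zeta_1$.
\end{lem}

\begin{proof}
Consider a path that runs straight from $0$ to a point of $[0,\eta]+i\eta$. If that point is $\eta+i\eta$, the path continues horizontally to $\zeta_1+i\eta$. Let $\mathsf t$ be its unit tangent. Near $0$,
\[
\Lambda_1,\Lambda_3=\frac18+O(\zeta),\qquad\Lambda_2=\frac2{\zeta^2}-\frac1\zeta+O(1),\qquad\Lambda_4=\frac2{\zeta^2}+\frac1\zeta+O(1),
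\]
with remainders that are holomorphic and real on the real axis. Put $D=\omega\Im\zeta/|\zeta|^3$. The quantity $\Re(2i\omega\mathsf t\zeta^{-2})$ equals $2D$ on the first segment and is at least $2\sqrt2\,D$ on the second. The remaining terms of $\Lambda_2$ and $\Lambda_4$ contribute $O(|\zeta|D)$. So, if $\zeta_0$ is small,
\[
\Re(i\omega\mathsf t\Lambda_j)\ge D\qquad\text{for }j=2,4 .
\]
Consequently, if $j$ is fast and a function $g$ satisfies $|g'+i\omega\Lambda_jg|\le E$ on a piece of the path, then $|g|$ decreases wherever it exceeds $E/D$. On that piece,
\begin{equation}\label{eq:barrier}
|g|\le\max\big\{|g(\text{initial point})|,\ \sup E/D\big\}.
\end{equation}

Let $K_1$ be a large constant depending only on $K$. We argue on the initial piece of the path where $|y|\le K_1$. By \eqref{eq:sigma}, the sources $\sigma_j$ are smaller than any power of $\omega$ there. For fast $j$, equation \eqref{eq:modes} gives $|y_j'+i\omega\Lambda_jy_j|\le C\sqrt\omega/|\zeta|$. Since $y_j(0)=0$, inequality \eqref{eq:barrier} yields
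\begin{equation}\label{eq:fast1}
|y_2|+|y_4|\le C\big(\omega^{-1/2}|\zeta|+\omega^{1/2}|\zeta|^2\big)\le C\omega^{1/6}|\zeta|\qquad\text{for }|\zeta|\le\omega^{-1/3}.
\end{equation}

The expansions of the $\Lambda_j$ show that all denominators in \eqref{eq:nf} are bounded away from zero near $0$. For fast $j$, the coefficients of $B_j$ therefore have at most a simple pole at $0$. Then \eqref{eq:nfeq} gives $|z_j'+i\omega\Lambda_jz_j|\le C|\zeta|^{-2}$. For $|\zeta|\ge\omega^{-1/3}$ we also have $|z_j-y_j|\le C\omega^{-1/6}$ and $D\ge2|\zeta|^{-3}$. By \eqref{eq:barrier} and \eqref{eq:fast1},
\begin{equation}\label{eq:fast2}
|y_2|+|y_4|\le C\big(\omega^{-1/6}+|\zeta|\big)\qquad\text{for }|\zeta|\ge\omega^{-1/3}.
\end{equation}

For slow $j$, the coefficients of $B_j$ are holomorphic at $0$. They are $O(\zeta^2)$ when the monomial contains a fast factor. Hence \eqref{eq:nfeq} gives
\[
|z_j'+i\omega\Lambda_jz_j|\le C\Big(1+\frac{|y_2|+|y_4|}{|\zeta|}\Big).
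\]
By \eqref{eq:fast1} and \eqref{eq:fast2}, the integral of the right-hand side along the path is at most $C\zeta_1+C\omega^{-1/6}\log\omega$. Since $|\omega\Im S_j|\le32$ for slow $j$, we conclude that
\[
|e^{i\omega S_j}y_j-y_j(0)|\le C\zeta_1+o(1),\qquad j=1,3 .
\]
Choose first $K_1$ large, then $\zeta_0$ small, then $\omega$ large. The estimates above then improve the bound $|y|\le K_1$, so they hold on the whole path.

At $\zeta_1+i\eta$ we have $\Im S_j>0$, whence $|\alpha_j|\le2|y_j|$ for fast $j$. The claimed estimate for $\alpha$ thus holds at this point. On the vertical segment down to $\zeta_1$, the factors $e^{\pm i\omega S_j}$ are bounded in terms of $\zeta_1$. So $\alpha'=O(\sqrt\omega)$ there as long as $\alpha$ stays bounded, and $\alpha$ changes by $O(\omega^{-1/2})$.
\end{proof}

The second estimate identifies the only two points of $(0,1)$ at which the amplitudes change.

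\begin{lem}\label{lem:resonance}
There are absolute constants $\Gamma\ne0$, $\ell>0$ and $\ell_0\in\R$ such that the following holds. For fixed $\zeta_1\in(0,\zeta_0]$ and $\zeta_2\in(\frac{24}{25},1)$, and all large $\omega$, we have $|\alpha|\le C$ on $[\zeta_1,\zeta_2]$, and
\[
\alpha_1(\zeta_2)=A+o(1),\qquad\alpha_2(\zeta_2)=e^{i\omega\ell_0}b+\theta\,\Gamma e^{-i\omega\ell}|A|^2A+o(1).
\]
\end{lem}

\begin{proof}
We first locate the zeros of the denominators in \eqref{eq:nf}. On $(0,1)$,
\[
0<\Lambda_3<\tfrac18<\Lambda_1<\tfrac12<\Lambda_2<\Lambda_4-1 .
\]
Thus $\gamma\cdot\Lambda>\Lambda_j$ if $j$ is slow, or if the monomial contains $y_j$ or $y_4$. If $j=4$ and the monomial does not contain $y_4$, then $\gamma\cdot\Lambda\le2\Lambda_3+\Lambda_2<\Lambda_4$. The only remaining case is $j=2$ with the monomial $y_1^2y_3$, which we call resonant.

Its phase is $S_*=2S_1+S_3-S_2$. The Taylor coefficients of $k_1$ at $0$ are positive and $\Lambda_3(\zeta)=\Lambda_1(-\zeta)$, so $|\Lambda_3'|\le\Lambda_1'$. As $\Lambda_2'<0$, we get $S_*''>0$ on $(0,1)$. At $\zeta_*=\frac{24}{25}$ we have
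\[
k_1=\tfrac53,\qquad k_3=\tfrac56,\qquad k_2=\tfrac52,\qquad2k_1^2+k_3^2=k_2^2 .
\]
Hence $\zeta_*$ is the unique critical point of $S_*$, and it is nondegenerate. We set
\[
\ell=S_*(\zeta_*)=\int_0^{\zeta_*}(\Lambda_1+\Lambda_3)\:\d\zeta+\int_{\zeta_*}^1(\Lambda_2-\Lambda_1)\:\d\zeta>0,\qquad\ell_0=S_2(\tfrac34).
\]

Fix a small $r>0$. Split $[\zeta_1,\zeta_2]$ into the intervals of radius $r$ around $\frac34$ and $\zeta_*$, and the three remaining intervals. Let $\tilde\alpha_j=p_j^{1/2}e^{i\omega S_j}z_j$. In the following computations we assume that $\alpha$ is bounded, so that $\tilde\alpha=\alpha+O(\omega^{-1/2})$.

\smallskip\noindent\emph{The three remaining intervals.} By \eqref{eq:nfeq} and \eqref{eq:sigma},
\[
\tilde\alpha_j'=\sum_\gamma d_{j\gamma}(\zeta)\,e^{-i\omega(\gamma\cdot S-S_j)}\,\tilde\alpha^\gamma+O(\omega^{-1/2}).
\]
The coefficients $d_{j\gamma}$ are smooth and independent of $\omega$, and the monomials are $\tilde\alpha_{j^*}$ and monomials of degree five. The phases $\gamma\cdot S-S_j$ are real analytic and nonconstant. This is clear for the linear monomial. For the others, note that
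\[
2\Lambda(1)=(1,\,1,\,3-2\sqrt2,\,3+2\sqrt2).
\]
Thus the rational part of $2\gamma\cdot\Lambda(1)$ is at least $5$, whereas that of $2\Lambda_j(1)$ is at most $3$. Each phase therefore has finitely many critical points in $[\zeta_1,\zeta_2]$. The function $\tilde\alpha$ is Lipschitz uniformly in $\omega$, so we may integrate by parts outside small neighborhoods of these points. We conclude that the oscillation of $\alpha$ on each of the three intervals is $o(1)$.

\smallskip\noindent\emph{The interval around $\frac34$.} Here \eqref{eq:nfeq} gives
\[
\tilde\alpha_j'=e_jp_j^{1/2}e^{i\omega S_j}\sigma_j+O(1),
\]
with a constant independent of $r$. By \eqref{eq:sigma}, the first term is bounded in $L^1$. Its integral is $o(1)$ for $j=3,4$. It is also $o(1)$ for $j=1$, by an integration by parts, since $\Lambda_1<2$. At $\zeta=\frac34$ we have $\Lambda_2=2$, $\Lambda_2'=-8$ and $e_2p_2^{1/2}=-2^{-1/2}$. With the substitution $\tau=\sqrt\omega(\zeta-\frac34)$ and \eqref{eq:chi}, the integral for $j=2$ is
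\[
-2^{-1/2}\,b\,e^{i\omega\ell_0}\int_\R\chi(\tau)e^{-4i\tau^2}\:\d\tau+o(1)=e^{i\omega\ell_0}b+o(1).
\]

\smallskip\noindent\emph{The interval around $\zeta_*$.} Here we omit the resonant monomial from $B_2$. Then, with constants independent of $r$,
\[
\tilde\alpha_j'=O(1)\quad(j\ne2),\qquad\tilde\alpha_2'=\theta\sqrt\omega\,c_*e^{-i\omega S_*}\tilde\alpha_1^2\tilde\alpha_3+O(1),
\]
where $c_*=e_2(p_1p_3)^{-1/2}$ does not vanish. The primitive of $\sqrt\omega\,c_*e^{-i\omega S_*}$ is bounded by van der Corput's lemma. By stationary phase, its increment over the interval is $\Gamma e^{-i\omega\ell}+o(1)$, where
\[
\Gamma=c_*(\zeta_*)\,e^{-i\pi/4}\big(2\pi/S_*''(\zeta_*)\big)^{1/2}\ne0 .
\]
Since $\tilde\alpha_1^2\tilde\alpha_3$ is Lipschitz, an integration by parts shows that $\alpha_2$ changes by $\theta\,\Gamma e^{-i\omega\ell}\alpha_1^2\alpha_3+O(r)+o(1)$. The other amplitudes change by $O(r)+o(1)$.

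\smallskip
We now start from Lemma \ref{lem:origin} and go through the five intervals in order. For small $r$ and large $\omega$, the estimates above bound $\alpha$ by a constant depending only on $K$, so a continuity argument justifies the boundedness assumption. They also give the two formulas of the statement, with an error $O(\zeta_1)+O(r)+o(1)$. The value $\alpha(\zeta_2)$ depends neither on $\zeta_1$ nor on $r$, and both can be taken arbitrarily small. The lemma follows.
\end{proof}

The third estimate concerns the turning point $\zeta=1$ and the region beyond it. This is where the hypothesis on $\mathfrak m$ is used.

\begin{lem}\label{lem:turning}
There is $\delta_0>0$, with $\zeta_2:=(1+\delta_0)^{-2}>\frac{24}{25}$, such that
\[
|\bu|+|\bv|\le C\omega^{1/6}\quad\text{on }(0,1+\delta_0],\qquad\alpha_2(\zeta_2)=-i\alpha_1(\zeta_2)+o(1).
\]
\end{lem}

\begin{proof}
\emph{Step 1: a rough bound.} Let $\bY=(\bu,\bv)$. By hypothesis, $|u_1|,|v_1|\le\omega^{1/5}$ on $[1/\omega,2]$. There, \eqref{eq:uv} gives
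\[
u_1'=i\omega u_2+O(\omega^{11/10}),\qquad|u_2'|\le C\omega\big(|u_2|+\omega^{1/5}\big).
\]
Integrate the first relation over an interval of length $c/\omega$ containing a maximum point of $|u_2|$, with $c$ small. This yields $|u_2|\le C\omega^{1/5}$, and the same argument applies to $v_2$. The Gronwall lemma on $(0,1/\omega]$, with a continuity argument, then gives
\begin{equation}\label{eq:rough}
|\bY|\le C\omega^{1/5}\qquad\text{on }(0,2].
\end{equation}

\emph{Step 2: the values at $\xi=0$.} For $\Re t<0$, dominated convergence shows that
\[
u(t,\xi)\to C_1(-t)^{\nu/2},\qquad h(t,\xi)\to C_2(-t)^{(\nu-1)/2}\qquad\text{as }\xi\to0,
\]
with $C_1,C_2\in\C$ independent of $t$. The same holds for imaginary $t\ne0$. Indeed, $\Phi$, $H$, $\xi\Phi'$ and $\xi H'$ are bounded. So one integration by parts bounds the contribution of $\lambda\ge\lambda_0$ to $\cL_\beta$ by $O(\lambda_0^{\beta-1}/|t|)$, uniformly in $\xi$ and in $\Re t\le0$. Since $\arg(-t_\omega)=\frac\pi2$, we obtain
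\begin{equation}\label{eq:match}
|\bu(0)|=e^{-\pi\omega/2}|\bv(0)|\le C\omega^{1/5}e^{-\pi\omega/2}.
\end{equation}

\emph{Step 3: normal form near $\xi=1$.} Write \eqref{eq:uv} near $\xi=1$ as
\[
\bY'=\omega\,\mathsf A_\omega(\xi)\bY+\sqrt\omega\,\mathsf N(\xi,\bY)+O(\omega^{-10}),
\]
where $\mathsf N$ is a cubic polynomial in $\bY$. By \eqref{eq:eig}, the matrix $\mathsf A_\omega(1)$ converges to a matrix with eigenvalues
\[
(\lambda_1,\dots,\lambda_4)=2i\,(1,\,1,\,1-\sqrt2,\,1+\sqrt2).
\]
Comparing rational parts, we see that $\gamma\cdot\lambda\ne\lambda_j$ whenever $|\gamma|\ge2$. Consider the operator
\[
\mathcal HP=DP\,\mathsf A_\omega\bY-\mathsf A_\omega P
\]
on polynomial maps $\C^4\to\C^4$ whose monomials have degree between $3$ and $43$. For $\xi=1$ and $\omega=\infty$, its eigenvalues are the numbers $\gamma\cdot\lambda-\lambda_j$. Hence $\mathcal H$ is invertible, smoothly in $\xi$ and with uniform bounds, for $|\xi-1|\le2\delta_0$ and large $\omega$, if $\delta_0$ is small. We fix such a $\delta_0$, with $(1+\delta_0)^{-2}>\frac{24}{25}$.

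Put $P_{-1}=0$ and $P_0=\bY$, and define recursively
\[
\mathcal HP_m=-DP_{m-1}\,\mathsf N-\partial_\xi P_{m-2},\qquad1\le m\le21 .
\]
The monomials of $P_m$ have degree between $3$ and $2m+1$. By \eqref{eq:rough}, the function $\bZ=\sum_{m=0}^{21}\omega^{-m/2}P_m(\xi,\bY)$ satisfies
\begin{equation}\label{eq:Z}
|\bZ-\bY|\le C\omega^{-1/10}|\bY|,\qquad|\bZ'-\omega\mathsf A_\omega\bZ|\le C\omega^{-10}(1+|\bY|)^{45}\le C\omega^{-1}.
\end{equation}

\emph{Step 4: crossing the turning point.} Write $\bZ=(\bZ_u,\bZ_v)$, $\xi_+=1+\delta_0$ and $\xi_-=1-2\delta_0$. By Lemma \ref{lem:resonance}, $\bY(\xi_+)=O(1)$. The second pair of eigenvalues in \eqref{eq:eig} is real and distinct. After a smooth diagonalization, the Gronwall lemma shows that the propagator of the linear system for $\bv$ is bounded on $[0,2]$, uniformly in $\omega$. Thus $\bZ_v=O(1)$ on $[\xi_-,\xi_+]$.

The solutions of the linear system for $\bu$ are $\bw=e^{i\omega\xi^2}\big(w,\,2\xi w+w'/(i\omega)\big)$, where $w$ solves \eqref{eq:weber}. Let $\bw_1,\bw_2$ correspond to the solutions of Lemma \ref{lem:airy}. Their determinant has modulus $2+o(1)$. Writing $\bZ_u=g_1\bw_1+g_2\bw_2$, we infer from \eqref{eq:rough} and \eqref{eq:Z} that
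\[
|g_1'|\le C\omega^{-5/6}e^{\omega\varsigma},\qquad|g_2'|\le C\omega^{-5/6}e^{-\omega\varsigma},\qquad|g_1(\xi_+)|\le C,\qquad|g_2(\xi_-)|\le C\omega\,e^{-\omega\varsigma(\xi_-)}.
\]
The function $\varsigma$ is nonincreasing, and $\varsigma(\xi_-)>\varsigma(1-\delta_0)$. Integrating $g_1$ from the right and $g_2$ from the left, we get
\[
|g_1|\le Ce^{\omega\varsigma},\qquad|g_2|\le C\omega^{-5/6}e^{-\omega\varsigma}\qquad\text{on }[1-\delta_0,\xi_+].
\]
Therefore $|\bY|\le C\omega^{1/6}$ on this interval, and $\bu=g_1\bw_1+o(1)$ at $\xi_+$.

At $\xi_+$, Lemma \ref{lem:airy} gives
\[
\bw_1=\tfrac12(\xi^2-1)^{-1/4}e^{i\omega\xi^2}\sum_\pm e^{\pm i(\omega\Theta-\pi/4)}\big(1,\,2\xi\pm2\sqrt{\xi^2-1}\big)+o(1).
\]
On the other hand $\bu=\xi^\nu\sum_{j=1}^2y_j\,(1,k_j/\xi)$, where $k_1/\xi$ and $k_2/\xi$ are $2\xi-2\sqrt{\xi^2-1}$ and $2\xi+2\sqrt{\xi^2-1}$. It follows that $y_2=-ie^{2i\omega\Theta(\xi_+)}y_1+o(1)$ at $\zeta_2$. Finally,
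\[
S_1(\zeta_2)-S_2(\zeta_2)=\int_{\zeta_2}^1\frac{2\sqrt{1-\zeta}}{\zeta^2}\:\d\zeta=2\Theta(\xi_+),
\]
and so $\alpha_2(\zeta_2)=-i\alpha_1(\zeta_2)+o(1)$.

\emph{Step 5: beyond the turning point.} On $[0,1-\delta_0/2]$, the leading matrix in the equation for $\bu$ has eigenvalues with real parts $\pm2\omega\sqrt{1-\xi^2}$. By \eqref{eq:rough} and \eqref{eq:sigma}, the other terms are bounded by $C\omega^{9/10}|\bu|+C\omega^{-10}$. Diagonalize smoothly, and integrate the decaying component from the left end and the growing one from the right end. Let
\[
J(\xi)=\omega^{-10}+\omega^{1/5}e^{-c\omega(1-\delta_0/2-\xi)},
\]
with $c$ small. In view of \eqref{eq:rough} and \eqref{eq:match}, we obtain
\[
\sup|\bu|/J\le C+C\omega^{-1/10}\sup|\bu|/J .
\]
Hence $|\bu|\le C\omega^{-10}$ on $[0,1-\delta_0]$. There $\bv$ solves its linear system up to an error $O(\omega^{-9})$. Since $|\bv(1-\delta_0)|\le C\omega^{1/6}$, the same bound holds on $[0,1-\delta_0]$.
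\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Lemmas \ref{lem:resonance} and \ref{lem:turning} give (iii). They also give $|\bY|\le C\omega^{1/6}$ for $0<\xi\le\zeta_0^{-1/2}$, which implies (i).

For (ii) we estimate $f$ on the line $\Im\zeta=\eta$. Lemma \ref{lem:origin} bounds $y$ for $0\le\Re\zeta\le\zeta_0$. If $\tau\ge\zeta_0$, the segment from $\tau$ to $\tau+i\eta$ has length $O(1/\omega)$ in the variable $\xi=\zeta^{-1/2}$. The Gronwall lemma applied to \eqref{eq:uv}, with a continuity argument, shows that $|\bY|\le C\omega^{1/6}$ at $\tau+i\eta$ as well. The values of $f$ for $\Re\zeta<0$ are given by those of $f^\sharp$ for $\Re\zeta>0$. Derivatives are estimated by \eqref{eq:fq} for bounded $\zeta$, and by \eqref{eq:uv} and $f=\xi^{-\nu}u_1$, $f^\sharp=\xi^{-\bar\nu}v_1$ for large $\zeta$. Altogether,
\[
|f^{(m)}(\tau+i\eta)|\le C_\omega(1+|\tau|)^{-\frac14-m},\qquad\tau\in\R,\quad m=0,1,2,
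\]
with $C_\omega$ locally bounded in $\omega$. Now
\[
f(\tau+i\eta)=\int_0^\infty e^{-i\lambda\tau/(8\omega)}\,e^{\kappa\lambda}\lambda^{-\frac34-\frac{i\omega}2}\,\Phi(\sqrt\lambda)\:\d\lambda .
\]
We invert this Fourier transform. For $\lambda\le1$, split the inversion integral at $|\tau|=1/\lambda$ and integrate by parts once in the outer part. For $\lambda\ge1$, integrate by parts twice. The result is
\[
e^{\kappa\lambda}\lambda^{-3/4}|\Phi(\sqrt\lambda)|\le C_\omega\min\{\lambda^{-3/4},\lambda^{-2}\}.
\]
Thus $|\Phi(\xi)|\le C_\omega e^{-\kappa\xi^2}\min\{1,\xi^{-5/2}\}$, which gives (ii).
\end{proof}

\subsection{Passage to the limit as \texorpdfstring{$d\to+\infty$}{d tends to infinity}}\label{ssec:limit}
We now fix the parameters. Put $a_*=|\Gamma|^{-1/2}$. Since $\ell>0$, there are arbitrarily large $\omega_*$ with $\Gamma e^{-i\omega_*\ell}=-i|\Gamma|$. For such a value, and for $a>0$, define
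\[
P(a,\omega)=-ia-\Gamma e^{-i\omega\ell}a^3=-ia\Big(1-\frac{a^2}{a_*^2}\,e^{-i(\omega-\omega_*)\ell}\Big)
\]
and
\[
\Omega=\Big(\frac{a_*}2,\,2a_*\Big)\times\Big(\omega_*-\frac1\ell,\,\omega_*+\frac1\ell\Big).
\]
The only zero of $P$ in $\overline\Omega$ is $(a_*,\omega_*)$, and it is nondegenerate. There is $\eps\in(0,1)$, independent of $\omega_*$, such that $|P|\ge2\eps$ on $\partial\Omega$.

We apply Proposition \ref{prop:apriori} with this $\eps$ and with $K=10a_*+2$. We fix $\omega_*\ge\bar\omega+2/\ell$ and $\kappa=\omega_*^{-2}$, and we let $R_*$ be the supremum of $R_\omega$ over $|\omega-\omega_*|\le1/\ell$. For $d<\infty$, let $\mathcal U_d$ be the bounded open set of all $(\Phi,b,a,\omega)\in X_d\times\C\times\R^2$ such that
\begin{equation}\label{eq:box}
\|\Phi\|_{X_d}<R_*,\qquad\mathfrak m(\Phi,\omega)<\omega^{1/5},\qquad|b|<K,\qquad(a,\omega)\in\Omega .
\end{equation}
We consider the system
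\begin{equation}\label{eq:homotopy}
\begin{cases}
\Phi=\cG_d\big(\theta\sqrt\omega\,\cC_\omega(\Phi)+b\,\Sigma_\omega\big),\\
A(\Phi,\omega)=\theta a,\\
\tau e^{i\omega\ell_0}b+(1-\tau)P(a,\omega)=0,
\end{cases}
\end{equation}
where $(\theta,\tau)$ runs along the broken line $\mathcal P$ from $(0,0)$ to $(1,0)$ and then to $(1,1)$.

\begin{lem}\label{lem:boundary}
There is $d_0$ such that, for all finite $d\ge d_0$ and all $(\theta,\tau)\in\mathcal P$, system \eqref{eq:homotopy} has no solution on $\partial\mathcal U_d$.
\end{lem}

\begin{proof}
First take $d=\infty$, and consider a solution of \eqref{eq:homotopy} that satisfies the non-strict version of \eqref{eq:box}. We claim that it satisfies \eqref{eq:box} itself. The first two conditions follow from Proposition \ref{prop:apriori}(i)--(ii). Part (iii) gives
\[
|b|\le2a_*+8|\Gamma|a_*^3+\eps<K .
\]
If $\tau=0$, then $P(a,\omega)=0$. Otherwise $\theta=1$, and part (iii) reads $|e^{i\omega\ell_0}b-P(a,\omega)|\le\eps$. The last equation of \eqref{eq:homotopy} then gives $|P(a,\omega)|\le\eps$. In both cases $(a,\omega)\notin\partial\Omega$, and the claim is proved.

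Suppose now that there are solutions $(\Phi_d,b_d,a_d,\omega_d)\in\partial\mathcal U_d$, with parameters $(\theta_d,\tau_d)$, along a sequence $d\to\infty$. We may assume that all the finite-dimensional quantities converge. By Lemma \ref{lem:ops}, the sources
\[
\Psi_d=\theta_d\sqrt{\omega_d}\,\cC_{\omega_d}(\Phi_d)+b_d\Sigma_{\omega_d}
\]
have bounded norms in $Y_d$, and the functions $\cR_d^\pm\Psi_d$ are uniformly Lipschitz. Along a subsequence, the latter converge locally uniformly to functions $\Phi^\pm\in X_\infty$. Thus $\Phi_d\to\Phi=\frac12(\Phi^++\Phi^-)$, and $\Psi_d$ converges locally uniformly to the corresponding source $\Psi$.

Passing to the limit in distributions on $(0,\infty)$, we find $(\partial_\xi\mp i)\Phi^\pm=\Psi$. As $\Phi^\pm$ vanishes at infinity, $\Phi^\pm=\cR_\infty^\pm\Psi$. The functionals $A$ and $\mathfrak m$ also pass to the limit, so the limit solves \eqref{eq:homotopy} with $d=\infty$.

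Finally, $\rho_d\to\rho_\infty$ locally uniformly, and by \eqref{eq:green} the ratio $|\Phi_d|/\rho_d$ is small when both $\xi$ and $d$ are large. Hence $\|\Phi_d\|_{X_d}\to\|\Phi\|_{X_\infty}$. The limit therefore satisfies the non-strict version of \eqref{eq:box} but not \eqref{eq:box} itself. This contradicts the claim.
\end{proof}

\subsection{Identification of the profile}\label{ssec:ident}
Let $d\ge d_0$ be finite. By Lemma \ref{lem:ops}, system \eqref{eq:homotopy} describes the zeros of a compact perturbation of the identity in $X_d\times\R^4$. By Lemma \ref{lem:boundary}, its Leray--Schauder degree on $\mathcal U_d$ is constant along $\mathcal P$.

At $(\theta,\tau)=(0,0)$, the last equation forces $(a,\omega)=(a_*,\omega_*)$. We may therefore deform $\omega$ to $\omega_*$ in the first two equations without changing the set of solutions. These two equations are then linear and homogeneous in $(\Phi,b)$. They have only the trivial solution, since a multiple of any other solution would lie on $\partial\mathcal U_d$. By the product formula, the degree is $\pm1$.

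Consequently \eqref{eq:homotopy} has a solution in $\mathcal U_d$ for $(\theta,\tau)=(1,1)$. It satisfies $b=0$, and so
\[
(1+\Delta^2)\Phi=\sqrt\omega\,\Delta\cC_\omega(\Phi),\qquad A(\Phi,\omega)=a>0 .
\]
Define $u_*(t,x)=\omega^{1/4}\cL_{1/4}\Phi\big(t,|x|^2/(2d)\big)$ for $t<0$. Replacing $\xi$ by $\sqrt\lambda\,\xi$ multiplies $\Delta$ by $\sqrt\lambda$. Hence, for every $\lambda>0$,
\[
(\lambda+\Delta^2)\big[\lambda^{-3/4}\Phi(\sqrt\lambda\,\xi)\big]=\sqrt\omega\,\Delta\big[\lambda^{-1/4}\cC_\omega(\Phi)(\sqrt\lambda\,\xi)\big].
\]
We multiply by $e^{\lambda t}\lambda^{-i\omega/2}$, integrate in $\lambda$ and use \eqref{eq:product}. This shows that $u_*$ solves \eqref{eq:cubic} in distributions. By \eqref{eq:homog}, it has the required self-similar form with $U=u_*(-1,\cdot)$, and
\begin{equation}\label{eq:ustar}
|u_*(t,x)|\le C\big(|t|^{1/4}+|x|\big)^{-1}.
\end{equation}
In particular $u_*$ is smooth for $t<0$. It is not zero, since $u_*(t,x)\to\omega^{1/4}a\,(|x|^2/(2d))^\nu$ as $t\to0^-$ for $x\ne0$. Theorem \ref{thm:profile} is proved.

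\section{Finite-time blow-up on the torus}\label{sec:torus}

This section contains the proof of Theorem \ref{thm:blowup}. The dimension $d\ge d_0$ and the solution $u_*$ are now fixed, and constants may depend on them. Multiplying $\varphi$ by $c_0^{1/2}$, we may assume that $c_0=1$. All functions below take values in $\R^N$ and are even in each variable $x_i$.

\subsection{The linearized problem}
Let $\mathsf f(s)=|s|^2s$, $V=D\mathsf f(u_*)$ and $\varrho=e^{\pi/\omega}$. Then $u_*(t,x)=\varrho\,u_*(\varrho^4t,\varrho x)$. Together with \eqref{eq:ustar}, this gives
\begin{equation}\label{eq:V}
V(t,x)=\varrho^2V(\varrho^4t,\varrho x),\qquad|V(t,x)|\le C\big(|t|^{1/2}+|x|^2\big)^{-1}.
\end{equation}
For $\delta\in(0,\frac14)$, let $Z$ be the space of measurable functions on $(-1,0)\times\R^d$ with finite norm $\|w\|_Z=\operatorname{ess\,sup}|t|^{1/4-\delta}|w|$. We write
\[
\cD g(t)=\int_{-1}^t\Delta G_{t-s}*g(s)\:\d s .
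\]
By \eqref{eq:kernel},
\begin{equation}\label{eq:duhamel}
\|\cD g\|_Z\le C\operatorname{ess\,sup}|t|^{3/4-\delta}|g| .
\end{equation}

\begin{lem}\label{lem:linear}
There are $\delta\in(0,\frac14)$, a finite-dimensional space $E\subset C_c^\infty(\R^d;\R^N)$ and a bounded linear map $\mathcal S:Z\to Z\times E$ such that $(w,e)=\mathcal Sk$ satisfies
\[
w=G_{t+1}*e+\cD(Vw)+k .
\]
\end{lem}

\begin{proof}
Let $C_0$ be the space of continuous functions vanishing at infinity. Given $e\in C_0$, the linear Volterra equation
\[
\tilde w=G_{t+1}*e+\cD(V\tilde w+Vk)
\]
has a unique solution $\tilde w\in C([-1,0);C_0)$. We shall take $w=\tilde w+k$.

Set $t_j=-\varrho^{-4j}$ and $w_j=\varrho^{-j}\tilde w(t_j,\varrho^{-j}\cdot)$. By \eqref{eq:V}, the equation on $[t_j,t_{j+1}]$ rescales to the same equation on $[t_0,t_1]$, with $k$ replaced by a function bounded by $C\varrho^{-4\delta j}\|k\|_Z$. Thus
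\[
w_{j+1}=\mathsf Mw_j+g_j,\qquad w_0=e,\qquad\|g_j\|_{C_0}\le C\varrho^{-4\delta j}\|k\|_Z,
\]
where $\mathsf M$ is a bounded operator on $C_0$ and $g_j$ depends linearly on $k$.

Let $\mathsf M_0$ be the corresponding operator for $V=0$. It satisfies $\|\mathsf M_0^j\|\le\varrho^{-j}\|G_1\|_{L^1}$. The difference $\mathsf M-\mathsf M_0$ is compact. Indeed, by \eqref{eq:kernel} and \eqref{eq:V}, it maps bounded sets to sets of uniformly Lipschitz functions that decay uniformly at infinity. Hence the spectrum of $\mathsf M$ in $\{|z|>\varrho^{-1}\}$ consists of isolated eigenvalues of finite multiplicity.

Choose $\delta$ so that the circle $|z|=\varrho^{-4\delta}$ does not meet the spectrum. Let $\Pi$ be the spectral projection for the exterior of this circle. It is real and has finite rank. By density, there is a finite-dimensional space $E\subset C_c^\infty$ that $\Pi$ maps isomorphically onto its range. Define $e\in E$ by
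\[
\Pi e=-\sum_{m\ge0}\mathsf M^{-m-1}\Pi g_m,
\]
the inverse being taken on the range of $\Pi$. Then
\[
\Pi w_j=-\sum_{m\ge j}\mathsf M^{j-m-1}\Pi g_m,\qquad(1-\Pi)w_j=\mathsf M^j(1-\Pi)e+\sum_{m<j}\mathsf M^{j-m-1}(1-\Pi)g_m .
\]
Both expressions are $O(\varrho^{-4\delta j}\|k\|_Z)$. The same bound holds for the rescaled solution between consecutive times. This means that $\|\tilde w\|_Z\le C\|k\|_Z$.
\end{proof}

\subsection{The nonlinear problem}
Let $L$ be a large integer power of $\varrho$. The change of unknown $\varphi\mapsto L^{-1}\varphi(T+L^{-4}t,L^{-1}x)$ takes $u_*(t-T,x)$ to $u_*(t,x)$. It turns \eqref{eq:CH} into the equation
\begin{equation}\label{eq:scaled}
\partial_t\varphi+\Delta^2\varphi=\Delta\big(\mathsf f(\varphi)+R_L(\varphi)\big),\qquad R_L(s)=L^{-3}R'(Ls),
\end{equation}
for $L$-periodic functions. By \ref{hyp:F},
\[
|R_L(s)|\le CL^{-1}(1+|s|^2),\qquad|DR_L(s)|\le CL^{-1}(1+|s|).
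\]
Denote by $\Per g$ the $L$-periodic extension of $g|_{Q_L}$. For $(w,e)\in Z\times E$, define
\begin{gather*}
\varphi=\Per(u_*+w),\qquad\varphi_{\rm in}=\Per\big(u_*(-1)+e\big),\qquad g=\mathsf f(\varphi)+R_L(\varphi)-\mathsf f(u_*)-Vw,\\
k(w,e)=\mathbf 1_{Q_L}\Big[G_{t+1}*\big(\varphi_{\rm in}-u_*(-1)-e\big)+\cD g\Big].
\end{gather*}

Let $\|(w,e)\|\le r\le1$, and let $L$ be so large that the elements of $E$ are supported in $\{|x|<L/4\}$. On $Q_L$, the function $g-R_L(\varphi)$ is the Taylor remainder of $\mathsf f$ at $u_*$. The points of $Q_{3L/2}\setminus Q_L$ are at distance at least $L/4$ from $L\mathbb Z^d$, so $|u_*|+|\Per u_*|\le C/L$ there. Hence
\[
|g|\le C(L^{-1}+r^2)\,|t|^{-3/4+\delta}\quad\text{on }Q_{3L/2},\qquad|g|\le C|t|^{-3/4}\quad\text{on }\R^d .
\]
The part of $g$ inside $Q_{3L/2}$ is estimated by \eqref{eq:duhamel}. The part outside contributes $O(L^{-2})$ on $Q_L$, because $\int_{|x|\ge L/4}|\Delta G_s|\le CL^{-2}$ by \eqref{eq:kernel}. Similarly, $\varphi_{\rm in}-u_*(-1)-e$ is bounded, and it is $O(L^{-1})$ on $Q_{3L/2}$. Its contribution on $Q_L$ is $O(L^{-1})$. The same estimates apply to differences, and we arrive at
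\[
\|k(w,e)\|_Z\le C(L^{-1}+r^2),\qquad\|k(w,e)-k(w',e')\|_Z\le C(L^{-1}+r)\,\|(w-w',e-e')\| .
\]
For $r=L^{-1/2}$ and $L$ large, the map $(w,e)\mapsto\mathcal Sk(w,e)$ is therefore a contraction of the ball of radius $r$. Let $(w,e)$ be its fixed point.

We add the identity of Lemma \ref{lem:linear} to the Duhamel formula $u_*=G_{t+1}*u_*(-1)+\cD\mathsf f(u_*)$. This gives
\[
\varphi=G_{t+1}*\varphi_{\rm in}+\cD\big(\mathsf f(\varphi)+R_L(\varphi)\big)\qquad\text{on }Q_L .
\]
Both sides are $L$-periodic, so the identity holds on $\R^d$. Thus $\varphi$ solves \eqref{eq:scaled}. It is bounded on compact subintervals of $[-1,0)$, hence smooth for $-1<t<0$, and
\[
|\varphi-u_*|\le|t|^{-1/4+\delta}\qquad\text{on }Q_L .
\]
Being even and $L$-periodic in each variable, $\varphi$ is also even about each face of $Q_L$. The same is then true of the chemical potential, and the Neumann conditions follow. We take $\varphi(-\frac12)$ as initial datum and undo the scaling, with $T=L^{-4}/2$. This proves Theorem \ref{thm:blowup}.

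\end{document}
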